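\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sN}{\mathcal{N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
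\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ddiv}{div}

\title{Log canonical centres on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M10, 14E30, 14F18, 14J45}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complete intersection of dimension $n$, of arbitrary codimension and multidegree. We prove that a $\Q$-divisor on $X$ having a log canonical centre of codimension $c<\frac n2$ has degree at least $c$. Both the bound and its range are optimal. We apply this to the K-stability of Fano complete intersections.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}

On projective space, the singularities of a divisor of small degree cannot be concentrated in high codimension. De Fernex, Ein and Musta\c{t}\u{a} found the precise form of this principle:

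\begin{theorem}[\cite{dFEM03}] \label{theorem-dfem}
Let $D$ be an effective $\Q$-divisor of degree $\lambda$ on $\PP^n$ such that $(\PP^n,D)$ is log canonical, but not klt. Then the non-klt locus has codimension at most $\lambda$.
\end{theorem}

For questions of birational rigidity and K-stability one needs such estimates on a smooth complete intersection $X\subset \PP^{n+k}$ of dimension $n$. Let $H$ be the hyperplane class, and let $Z$ be a log canonical centre of codimension $c$ of an effective $\Q$-divisor $D\sim_\Q \lambda H$. There are two standard ways to bound $\lambda$ from below. One can project to $\PP^n$, but this loses a factor $\deg X$. Or one can use Pukhlikov's inequality $\mult_Z D\leq \lambda$, see \cite{Puk02} for hypersurfaces and \cite{Suz17} for complete intersections. It gives $\lambda\geq 1$ whatever the value of $c$, and it requires $\dim Z\geq k$. Conditions of the latter kind are the source of the restrictions on $k$ in \cite{Suz17, Zhu20}.

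So the problem is to decide whether, and in which range, the bound $\lambda \geq c$ survives on a complete intersection. To our knowledge this was open even for hypersurfaces. The answer is the range of the Lefschetz theorem, with no condition on the number of equations or on their degrees.

\begin{theorem} \label{theorem-main}
Let $X\subset\PP^{n+k}$ be a smooth complete intersection of dimension $n$, and let $D\sim_\Q\lambda H$ be an effective $\Q$-divisor. Let $Z$ be a log canonical centre of $(X,D)$ of codimension $c<\frac n2$. Then $\lambda\geq c$.
\end{theorem}

The pair only has to be log canonical at the generic point of $Z$, and $Z$ can be arbitrarily singular. Equality holds for a sum of $c$ general hyperplane sections. The statement is false for $c=\frac{n+1}{2}$ in every odd dimension $n \geq 3$, and for $c=\frac n2$ already on surfaces (Example \ref{example-sharp}). In particular there is a gap in the possible dimensions of non-klt loci:

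\begin{corollary} \label{corollary-gap}
Let $X$ and $D$ be as in Theorem \ref{theorem-main}. Then every irreducible component of the non-klt locus of $(X,D)$ has codimension at most $\lambda$ or at least $\frac n2$.
\end{corollary}

A folklore conjecture predicts that every smooth Fano complete intersection, other than a projective space or a quadric, is K-stable \cite[Conj.1.1, Conj.1.2]{CDG26}. Campo, DeVleming and Duarte Guerreiro have proved this for the general member of each family \cite{CDG26}. For hypersurfaces we refer to \cite{AZ22, AZ23, LX26}. For $k\geq 2$, the results we know that cover all smooth members concern intersections of two quadrics \cite{AGP06} and certain families of index one \cite{Zhu20, AZ23, Hu26}. Theorem \ref{theorem-main} controls the valuations with a large centre, uniformly in $k$ (see Notation \ref{notation-S} for the invariants $A$ and $S$):

\begin{theorem} \label{theorem-large-centres}
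Let $X$ be a smooth complete intersection of dimension $n\geq 3$, polarised by $H$. Let $E$ be a prime divisor over $X$ whose centre has dimension larger than $\frac n2$. Then
$$
A(E)\geq \frac{2(n+1)}{5}\, S(E).
$$
\end{theorem}

\begin{corollary} \label{corollary-kstable}
Let $X$ be a smooth Fano complete intersection of dimension $n$ and index $r$, defined by any number of equations of degree at least $15$. If $n+1\geq 10r$, then $X$ is K-stable.
\end{corollary}

We do not prove the conjecture in general. Unlike Theorem \ref{theorem-main}, the last two statements involve constants that we do not expect to be optimal.

\subsection{Outline of the paper}

The stability of the tangent bundle of a Fano complete intersection is usually derived from the vanishing of twisted differential forms \cite{Fle81, PW95}. In Section \ref{section-forms} we prove a version of this vanishing that is insensitive to pull-back: if $g\colon W\to X$ is a morphism from a projective manifold of dimension larger than $c$, then $g^*(\Omega^c_X(c))$ does not contain a big line bundle.

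A centre of codimension $c$ with $\lambda<c$ will produce such a line bundle on a resolution $W \to Z$, namely the determinant of the saturated conormal sheaf, twisted by $cH$. If $Z$ is smooth, its bigness is Kawamata's subadjunction theorem \cite{Kaw98}. For singular $Z$ this is not enough. Subadjunction gives an effective boundary only on the normalisation of $Z$, whereas our vanishing theorem needs a smooth model, and there the boundary has negative coefficients. We show in Section \ref{section-subadjunction} that they are compensated by the zeros of the Jacobian of $W\to X$. For this we make a local base change which turns the centre into a section of a smooth morphism.

Theorem \ref{theorem-main} is proved in Section \ref{section-main}, and Section \ref{section-stability} contains the applications to K-stability.

\section{Notation and basic definitions}

All varieties are defined over $\C$. Our references are \cite{KM98} for singularities of pairs and \cite{Laz04} for positivity and multiplier ideals. Coefficients of divisors are rational.

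\begin{setup} \label{setup}
A smooth complete intersection $X\subset\PP^{n+k}$ has dimension $n$ and is cut out by $k\geq 1$ equations of degrees $d_1,\ldots,d_k\geq 2$. We set
$$
d:=\prod_{i=1}^k d_i=H^n, \qquad e:=\sum_{i=1}^k (d_i-1),
$$
so that $K_X\sim (e-n-1)H$. If $X$ is Fano, its index is $r=n+1-e$.
\end{setup}

\begin{definition} \label{definition-centre}
Let $D$ be an effective $\Q$-divisor on a smooth variety $X$. A subvariety $Z\subsetneq X$ is a log canonical centre of $(X,D)$ if the pair is log canonical at the generic point of $Z$, and $Z$ is the centre of a prime divisor over $X$ of log discrepancy zero.
\end{definition}

We will use the canonical bundle formula of Kawamata and Ambro in the following form.

\begin{fact}[{\cite[Thm.2]{Kaw98}, \cite[Thm.0.2]{Amb04}}] \label{fact-cbf}
Let $f\colon E\to T$ be a surjective morphism with connected fibres from a projective manifold onto a normal projective variety. Let $\Delta_E$ be a $\Q$-divisor on $E$ with simple normal crossing support, not necessarily effective. Denote by $E_\eta$ the generic fibre, and assume that
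\begin{itemize}
\item $K_E+\Delta_E\sim_\Q f^*L$ for a $\Q$-Cartier divisor $L$ on $T$;
\item the components of $\Delta_E$ that dominate $T$ have coefficient less than one; and
\item $H^0(E_\eta,\sO_{E_\eta}(\lceil-\Delta_E\rceil))$ has dimension one over $\C(T)$.
\end{itemize}
Then there is a projective resolution $\tau\colon W\to T$ such that
$$
\tau^*L\sim_\Q K_W+\sum_P (1-t_P)P+M
$$
with $M$ nef. Here $P$ runs through the prime divisors on $W$, and
$$
t_P=\inf_Q \frac{a(Q)}{\ord_Q(P)},
$$
where $Q$ runs through the prime divisors over $E$ whose image in $W$ is $P$, and $a(Q)$ is the log discrepancy of $Q$ with respect to $(E,\Delta_E)$.
\end{fact}

\begin{notation} \label{notation-S}
Let $X$ be a projective manifold of dimension $n$ with a very ample divisor $H$. An $m$-basis type divisor is a divisor
$$
\frac{1}{mN_m}\sum_{i=1}^{N_m}\ddiv(s_i)\sim_\Q H,
$$
where $s_1,\ldots,s_{N_m}$ is a basis of $H^0(X,\sO_X(mH))$. For a prime divisor $E$ over $X$, we denote by $A(E)$ its log discrepancy with respect to $X$, and by $S_m(E)$ the maximum of $\ord_E$ on the $m$-basis type divisors. The maximum is attained by every basis that is compatible with the filtration given by $\ord_E$. Recall that any two filtrations admit a common compatible basis. The numbers $S_m(E)$ converge to
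$$
S(E)=\frac{1}{H^n}\int_0^\infty \operatorname{vol}(H-tE)\,dt .
$$
We set $\delta(X,H):=\inf_E A(E)/S(E)$. For a subvariety $Z\subsetneq X$, we denote by $\delta_Z(X,H)$ the same infimum, taken over those $E$ whose centre contains $Z$.
\end{notation}

\begin{fact}[\cite{BJ20, FO18}] \label{fact-bj}
In the situation of Notation \ref{notation-S} the following holds.
\begin{enumerate}
\item For every $\epsilon>0$ there is an $m_0$ such that $S_m(E)\leq(1+\epsilon)S(E)$ for all $m\geq m_0$ and all $E$.
\item We have $\ord_E(D)\leq (n+1)S(E)$ for every effective $D\sim_\Q H$.
\item If $-K_X\sim rH$ with $0<r<\delta(X,H)$, then $X$ is K-stable.
\end{enumerate}
\end{fact}

\section{Twisted forms after pull-back} \label{section-forms}

\begin{lemma} \label{lemma-vanishing}
Let $X$ be a smooth complete intersection, and let $g\colon W\to X$ be a morphism from a projective manifold. Let $L$ be a nef and big line bundle on $W$. Then
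$$
H^0(W,g^*(\Omega_X^c(c))\otimes L^{-1})=0 \qquad \mbox{for } 1\leq c<\dim W.
$$
\end{lemma}

\begin{proof}
Set $V:=H^0(\PP^{n+k},\sO(1))$, and let $\sN:=\bigoplus_i\sO_X(1-d_i)$ be the conormal bundle of $X$ twisted by $\sO_X(1)$. Since $X$ is smooth, the conormal sequence and the Euler sequence give inclusions of subbundles
$$
\sN\subset\Omega_{\PP^{n+k}}(1)|_X\subset V\otimes\sO_X.
$$
Hence $\sE:=(V\otimes\sO_X)/\sN$ is locally free and contains $\Omega_X(1)$ as a subbundle. So it suffices to show that $g^*(\bigwedge^c\sE)\otimes L^{-1}$ has no sections.

We have a Koszul resolution by vector bundles
$$
0\to S^c\sN\to S^{c-1}\sN\otimes V\to\ldots\to\sN\otimes\bigwedge^{c-1}V\to\sO_X\otimes\bigwedge^cV\to\bigwedge^c\sE\to 0,
$$
and it remains exact after pull-back. Therefore it is enough to prove
$$
H^i(W,g^*(S^i\sN)\otimes L^{-1})=0\qquad\mbox{for }0\leq i\leq c.
$$
This bundle is a direct sum of duals of line bundles $L\otimes g^*\sO_X(m)$ with $m\geq 0$, all of which are nef and big. As $i\leq c<\dim W$, the Kawamata--Viehweg vanishing theorem applies.
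\end{proof}

Higher cohomology enters the proof, but not the statement. This allows us to remove the nefness assumption.

\begin{proposition} \label{proposition-not-big}
Let $X$ be a smooth complete intersection, and let $g\colon W\to X$ be a morphism from a projective manifold. Let $B$ be a divisor on $W$ admitting a non-zero morphism
$$
\sO_W(B)\to g^*(\Omega^c_X(c))
$$
for some $1\leq c<\dim W$. Then $B$ is not big.
\end{proposition}

\begin{proof}
Suppose that $B$ is big, and write $mB\sim A+G$ with $A$ ample and $G$ effective. A Bloch--Gieseker cover followed by a cyclic cover \cite[Thm.4.1.10, Prop.4.1.6]{Laz04} and a resolution of one irreducible component yields a generically finite surjection $h\colon W'\to W$ from a projective manifold such that $h^*G=mG'$ for an effective divisor $G'$. Set $L:=h^*B-G'$. Since $mL\sim h^*A$, this divisor is nef and big. The composition
$$
\sO_{W'}(L)\hookrightarrow\sO_{W'}(h^*B)\to (g\circ h)^*(\Omega_X^c(c))
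$$
is not zero, in contradiction to Lemma \ref{lemma-vanishing}.
\end{proof}

\section{Subadjunction on a resolution} \label{section-subadjunction}

In this section $X$ is an arbitrary projective manifold of dimension $n$, and $H$ is an ample divisor on $X$.

\begin{notation} \label{notation-conormal}
Let $Z\subsetneq X$ be a subvariety of dimension $j\geq1$ and codimension $c$, and let $g\colon W\to Z\subset X$ be a projective resolution. The differential $g^*\Omega^j_X\to\omega_W$ is a non-zero section of
$$
g^*(\bigwedge^jT_X)\otimes\omega_W\simeq g^*(\Omega_X^c\otimes\omega_X^{-1})\otimes\omega_W.
$$
Let $R_W\geq0$ be the divisorial part of its zero scheme, and set
$$
C_W:=g^*K_X-K_W+R_W.
$$
By construction there is a non-zero morphism
\begin{equation} \label{eqn-conormal}
\sO_W(C_W)\to g^*\Omega_X^c.
\end{equation}
If $Z$ is smooth and $W=Z$, then $\sO_W(C_W)$ is the determinant of the conormal bundle.
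\end{notation}

\begin{theorem} \label{theorem-subadjunction}
Let $D$ be an effective $\Q$-divisor on $X$, and let $Z$ be a log canonical centre of $(X,D)$ of positive dimension. For every rational $\epsilon>0$ there is a projective resolution $g\colon W\to Z$ such that
$$
C_W+g^*(D+\epsilon H)
$$
is pseudoeffective.
\end{theorem}

We first recall the tie-breaking argument of Kawamata and Shokurov. We include the proof because our pair is log canonical only at the generic point of $Z$.

\begin{lemma} \label{lemma-tie-breaking}
In the situation of Theorem \ref{theorem-subadjunction}, there are an effective $\Q$-divisor $D_1$ with $D+\epsilon H-D_1$ pseudoeffective and a log resolution $\mu\colon Y\to X$ of $(X,D_1)$ with the following property. Write $K_Y+\Delta=\mu^*(K_X+D_1)$. Then among the components of $\Delta$ whose image contains $Z$, one component $E$ has coefficient one and all the others have coefficient less than one. Moreover $\mu(E)=Z$.
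\end{lemma}

\begin{proof}
Let $\eta$ be the generic point of $Z$. Choose a projective log resolution $\mu$ of $D$ and $\sI_Z$ that contains a divisor $E_0$ of log discrepancy zero with centre $Z$. Write $\sI_Z\cdot\sO_Y=\sO_Y(-F)$, and let $\Sigma$ be the union of the exceptional locus and the supports of $\mu^*D$ and $F$. Fix $m$ such that $(m-1)\mu^*H-F$ is nef. There are arbitrarily small effective $\Q$-divisors $G$ with support $\Sigma$ such that $m\mu^*H-F-G$ is ample, and this is an open condition on the coefficients of $G$. Let $A$ be a general effective $\Q$-divisor in this ample class with coefficients less than one. Then
$$
N:=\mu_*(A+F+G)\sim_\Q mH \qquad\mbox{and}\qquad \mu^*N=A+F+G.
$$

For $0<a\ll1$ the pair $(X,(1-a)D)$ is klt at $\eta$. Let $b$ be the log canonical threshold of $N$ with respect to this pair at $\eta$. Considering $E_0$ we obtain
$$
b\leq a\,\frac{\ord_{E_0}(D)}{\ord_{E_0}(F)},
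$$
so we can fix $a$ such that $bm\leq \epsilon$ and $b<1$ for every choice of $G$. If now $G$ is small enough, the only divisors on $Y$ that can compute $b$ are components of $F$ with image $Z$. For a general choice of the coefficients of $G$, exactly one of them does. We set $D_1:=(1-a)D+bN$.
\end{proof}

The next lemma is the argument by which Kawamata proves that the boundary in the subadjunction formula is effective \cite{Kaw98}. It is of a local nature.

\begin{lemma} \label{lemma-lifting}
Let $U$ be a smooth variety, let $D$ be an effective $\Q$-divisor on $U$, and let $\mu\colon Y\to U$ be a projective log resolution. Write $K_Y+\Delta=\mu^*(K_U+D)$. Let $E$ be a component of $\Delta$ with coefficient one, and set $\Delta_E:=(\Delta-E)|_E$. Then every local section of
$$
\mu_*\sO_E(\lceil-\Delta_E\rceil),
$$
viewed as a rational function on $E$, is locally the pull-back of a regular function on $U$.
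\end{lemma}

\begin{proof}
We have $\lceil-\Delta\rceil=K_{Y/U}-\lfloor\mu^*D\rfloor$, so $R^1\mu_*\sO_Y(\lceil-\Delta\rceil)=0$ by local vanishing \cite[Thm.9.4.1]{Laz04}. Since $\Delta$ has simple normal crossing support, it follows that the restriction map
$$
\mu_*\sO_Y(\lceil E-\Delta\rceil)\to\mu_*\sO_E(\lceil-\Delta_E\rceil)
$$
is surjective. As $D$ is effective, the positive part of $\lceil E-\Delta\rceil$ is $\mu$-exceptional. Thus the sheaf on the left is contained in $\sO_U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-subadjunction}]
We replace $D$ by the divisor $D_1$ from Lemma \ref{lemma-tie-breaking} and use the notation of that lemma. We have to find a resolution such that $C_W+g^*D$ is pseudoeffective. Set $\Delta_E:=(\Delta-E)|_E$, and denote by $a(Q)$ the log discrepancy of a prime divisor $Q$ over $E$ with respect to $(E,\Delta_E)$.

\smallskip
{\em Step 1. The canonical bundle formula.}
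The components of $\Delta_E$ that dominate $Z$ have coefficient less than one. Hence
\begin{equation} \label{eqn-horizontal}
a(Q)>0 \qquad\mbox{for every $Q$ dominating $Z$,}
\end{equation}
and $\lceil-\Delta_E\rceil$ is effective on the generic fibre $E_\eta$ of $E\to Z$. By Lemma \ref{lemma-lifting} we have
$$
\C(Z)\subset H^0(E_\eta,\sO_{E_\eta})\subset H^0(E_\eta,\sO_{E_\eta}(\lceil-\Delta_E\rceil))\subset\C(Z).
$$
So the morphism from $E$ to the normalisation of $Z$ has connected fibres. By adjunction, $K_E+\Delta_E$ is the pull-back of $K_X+D$. Thus Fact \ref{fact-cbf} gives a resolution $g\colon W\to Z$ such that
$$
C_W+g^*D\sim_\Q R_W+\sum_P(1-t_P)P+M
$$
with $M$ nef. Fix a prime divisor $P\subset W$, and let $\rho$ be its coefficient in $R_W$. The theorem follows if we prove that
\begin{equation} \label{eqn-goal}
t_P\leq 1+\rho.
\end{equation}

\smallskip
{\em Step 2. The base change.}
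Let $U\subset X$ be an affine open set meeting $g(P)$ that carries \'etale coordinates $z_1,\ldots,z_n$ and on which $mD=\ddiv(\varphi)$ for some even integer $m>0$. The bundle $\Omega^j_U$ is generated by wedge products of the $dz_i$. After renumbering we can therefore assume that $g^*(dz_1\wedge\ldots\wedge dz_j)$ vanishes to order exactly $\rho$ along $P$. Choose an affine open set $W_0\subset g^{-1}(U)$ meeting $P$ on which $P$ has an equation $u$ and
$$
g^*(dz_1\wedge\ldots\wedge dz_j)=u^\rho\,\omega_0
$$
with $\omega_0$ a generator of $\omega_{W_0}$. The morphism $(z_1,\ldots,z_j)\colon U\to\mathbb A^j$ is smooth, so
$$
U':=U\times_{\mathbb A^j}W_0
$$
is smooth over $W_0$. The map $g$ defines a section of $U'\to W_0$. We denote its image by $W'\simeq W_0$, and replace $U'$ by the connected component that contains $W'$. The form
$$
\omega':=\omega_0\wedge dz_{j+1}\wedge\ldots\wedge dz_n
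$$
generates $\omega_{U'}$, and the projection $q\colon U'\to U$ satisfies
\begin{equation} \label{eqn-jacobian}
q^*(dz_1\wedge\ldots\wedge dz_n)=u^\rho\,\omega'.
\end{equation}

In particular $q$ is \'etale at the generic point of $W'$. It maps this point to the generic point of $Z$ and induces an isomorphism of residue fields. By base change, $E$ therefore determines a prime divisor $E'$ over $U'$ with centre $W'$ that maps birationally to $E$, and has log discrepancy zero with respect to $(U',q^*D)$. Let $\mu'\colon Y'\to U'$ be a projective log resolution of this pair that contains $E'$. Write
$$
K_{Y'}+\Delta'=\mu'^*(K_{U'}+q^*D),\qquad \Delta_{E'}:=(\Delta'-E')|_{E'}.
$$

\smallskip
{\em Step 3. Comparison of the two boundaries.}
Consider the rational pluricanonical forms
$$
\sigma:=\frac{(dz_1\wedge\ldots\wedge dz_n)^{\otimes m}}{\varphi},\qquad \sigma':=\frac{\omega'^{\otimes m}}{q^*\varphi}.
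$$
Their divisors on $\mu^{-1}(U)$ and on $Y'$ are $-m\Delta$ and $-m\Delta'$. So the Poincar\'e residues $\Res_E\sigma$ and $\Res_{E'}\sigma'$ have divisors $-m\Delta_E$ (over $U$) and $-m\Delta_{E'}$. By \eqref{eqn-jacobian} we have
$$
\Res_{E'}\sigma'=u^{-m\rho}\Res_E\sigma
$$
under the identification $\C(E')=\C(E)$.

Let $Q\subset E'$ be a prime divisor. We can view it as a divisor over $E$ whose image in $X$ meets $U$, and then $\ord_Q(\Res_E\sigma)=m(a(Q)-1)$. Hence the coefficient of $Q$ in $-\Delta_{E'}$ is
\begin{equation} \label{eqn-coefficient}
a(Q)-1-\rho\ord_Q(u).
\end{equation}

\smallskip
{\em Step 4. Conclusion.}
Suppose that \eqref{eqn-goal} fails. If $Q\subset E'$ is a prime divisor that dominates $P$, we then have $a(Q)>(1+\rho)\ord_Q(u)$. By \eqref{eqn-coefficient}, its coefficient in $\lceil-\Delta_{E'}\rceil$ is at least $\ord_Q(u)$. If $Q$ dominates $W'$, then $\ord_Q(u)=0$, and its coefficient in $\lceil-\Delta_{E'}\rceil$ is non-negative by \eqref{eqn-horizontal}.

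Thus $u^{-1}$ is a section of $\mu'_*\sO_{E'}(\lceil-\Delta_{E'}\rceil)$ near the generic point of $P\cap W_0\subset W'$. Since $q^*D$ is effective, Lemma \ref{lemma-lifting} applies to $(U',q^*D)$. It shows that $u^{-1}$ is a regular function on $W'$ at this point, which is absurd.
\end{proof}

\section{Centres of small codimension} \label{section-main}

\begin{proof}[Proof of Theorem \ref{theorem-main}]
Suppose that $\lambda<c$, and choose a rational $\epsilon>0$ with $\lambda+\epsilon<c$. By Theorem \ref{theorem-subadjunction} there is a resolution $g\colon W\to Z$ such that $C_W+(\lambda+\epsilon)g^*H$ is pseudoeffective. Since $g^*H$ is big, so is
$$
B:=C_W+c\,g^*H.
$$
By \eqref{eqn-conormal} there is a non-zero morphism $\sO_W(B)\to g^*(\Omega_X^c(c))$. Yet $\dim W=n-c>c$, so this contradicts Proposition \ref{proposition-not-big}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary-gap}]
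Let $Z$ be a component of the non-klt locus of codimension $c<\frac n2$, and let $t\leq 1$ be the log canonical threshold of $D$ at the generic point of $Z$. Some divisor of log discrepancy zero for $(X,tD)$ has a centre containing $Z$. This centre lies in the non-klt locus of $(X,D)$, so it is equal to $Z$. Theorem \ref{theorem-main} gives $c\leq t\lambda\leq\lambda$.
\end{proof}

\begin{example} \label{example-sharp}
Let $c\geq 2$ and $n=2c-1$. Consider the smooth quadric
$$
X=\{x_1y_1+\ldots+x_cy_c+z^2=0\}\subset\PP^{2c}.
$$
The linear space $Z=\{y_1=\ldots=y_c=z=0\}$ has codimension $c$ in $X$. Set
$$
D:=\frac12\{y_1=0\}+\sum_{i=2}^c\{y_i=0\}\sim_\Q\Big(c-\frac12\Big)H.
$$
The chart $x_1=1$ is an affine space with coordinates $x_2,\ldots,x_c,y_2,\ldots,y_c,z$, and on the subspace $\{y_2=\ldots=y_c=0\}$ we have $y_1=-z^2$. By inversion of adjunction $(X,D)$ is log canonical at the generic point of $Z$. The weighted blow-up with weight two on $y_2,\ldots,y_c$ and weight one on $z$ has log discrepancy zero. So $Z$ is a log canonical centre of codimension $c=\frac{n+1}2$, although $\lambda<c$.

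Let now $X\subset\PP^4$ be a smooth intersection of two quadrics, viewed as the blow-up of $\PP^2$ in five points. Let $l_1,\ldots,l_5$ be the exceptional lines, and let $l$ be the strict transform of the conic through the five points. Then
$$
l+\frac13\sum_{i=1}^5 l_i\sim_\Q\frac23H,
$$
so the theorem also fails for $c=\frac n2=1$.
\end{example}

\begin{remark}
Theorem \ref{theorem-main} remains true for a singular complete intersection whose singular locus has codimension at least $2c+2$. Indeed, a general linear section $X'$ of dimension $2c+1$ is then smooth. Restricting a log resolution, we see that $Z\cap X'$ is a log canonical centre of $(X',D|_{X'})$ of codimension $c$.
\end{remark}

\section{K-stability} \label{section-stability}

Throughout this section $X$ is a smooth complete intersection of dimension $n\geq3$. Note that a prime divisor $E \subset X$ with $E\sim aH$ has
\begin{equation} \label{eqn-divisor}
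S(E)=\frac{1}{a(n+1)}.
\end{equation}

\subsection{Large centres}

The following lemma is a special case of the method of Abban and Zhuang \cite{AZ22}.

\begin{lemma} \label{lemma-az}
Let $X'\subset X$ be a smooth hyperplane section, and let $Z'\subsetneq X'$ be a subvariety. Then
$$
\delta_{Z'}(X,H)\geq\min\Big\{n+1,\ \frac{n+1}{n}\,\delta_{Z'}(X',H)\Big\}.
$$
\end{lemma}

\begin{proof}
Let $\lambda>0$ be a rational number smaller than the right hand side, and let $E$ be a divisor over $X$ whose centre contains $Z'$. Choose an $m$-basis type divisor $D_m$ that is compatible with $E$ and with $X'$. Write $D_m=b_mX'+D'_m$ with $X'$ not in the support of $D_m'$. By \eqref{eqn-divisor} we have $b_m\to\frac1{n+1}$.

The restriction maps $H^0(X,\sO_X(i))\to H^0(X',\sO_{X'}(i))$ are surjective. Hence $D'_m|_{X'}$ is a non-negative combination of $i$-basis type divisors on $X'$, with $1\leq i\leq m$. The coefficients add up to $1-b_m$, and for fixed $i$ the coefficient tends to zero as $m\to\infty$. By Fact \ref{fact-bj}(1) and (2), the pair $(X',\lambda D'_m|_{X'})$ is therefore klt at the generic point of $Z'$ for $m\gg0$. Since $\lambda b_m<1$, inversion of adjunction shows that $(X,\lambda D_m)$ is log canonical at this point. Thus $A(E)\geq\lambda S_m(E)$, and we let $m\to\infty$.
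\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-large-centres}]
We show that
$$
\delta_Z(X,H)\geq\frac{2(n+1)}5
$$
for every subvariety $Z$ of codimension $c<\frac n2$, by induction on $c$ and, for fixed $c$, on $n$. If $c=1$, this follows from \eqref{eqn-divisor} and $\Pic(X)=\Z H$. So let $c\geq2$.

\smallskip
{\em 1st case. We have $n=2c+1$.}
Suppose that there is a divisor $E$ whose centre contains $Z$ and a rational number $\lambda$ such that
$$
\frac{A(E)}{S(E)}<\lambda<\frac{2(n+1)}{5}.
$$
Fix a smooth hyperplane section $H_0$ that does not contain $Z$. For $m\gg0$, let $D_m=b_mH_0+D'_m$ be an $m$-basis type divisor compatible with $E$ and $H_0$, where $b_m=S_m(H_0)$. Then $\lambda\ord_E(D'_m)=\lambda S_m(E)>A(E)$. Thus the log canonical threshold $t$ of $D'_m$ at the generic point of $Z$ is less than $\lambda$.

If $F$ is a divisor whose centre strictly contains $Z$, the induction hypothesis and Fact \ref{fact-bj}(1) give $\lambda\ord_F(D'_m)<A(F)$, for $m$ large independently of $F$. Hence $Z$ is a log canonical centre of $(X,tD'_m)$. By Theorem \ref{theorem-main} we have $\lambda(1-b_m)>t(1-b_m)\geq c$. Letting $m\to\infty$ we obtain
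$$
\lambda\geq\frac{c}{2c+1}(n+1)\geq\frac25(n+1),
$$
a contradiction.

\smallskip
{\em 2nd case. We have $n>2c+1$.}
Let $X'$ be a general hyperplane section, and set $Z':=Z\cap X'$. Then $Z'$ is a subvariety of codimension $c<\frac{n-1}2$ in $X'$, so $\delta_{Z'}(X',H)\geq\frac{2n}5$ by induction. Since $\delta_Z(X,H)\geq\delta_{Z'}(X,H)$, we conclude by Lemma \ref{lemma-az}.
\end{proof}

\subsection{Arbitrary centres}

To treat the remaining valuations we apply Nadel vanishing on a linear section, in the spirit of \cite{SZ19, Zhu20}. The numbers $d$ and $e$ are those of Setup \ref{setup}.

\begin{proposition} \label{proposition-delta}
Set $c:=\lceil\frac n2\rceil$. Then
$$
\delta(X,H)\geq\frac{2(n+1)}{5}\Big(1+\frac{e\,d^{1/c}}{c}\Big)^{-1}.
$$
\end{proposition}

\begin{proof}
Let $E$ be a prime divisor over $X$, let $p$ be a closed point of its centre, and fix a rational number $0<\lambda<\frac{2(n+1)}5$. Since $n\geq3$ we have $\lambda<c$. For $m\gg0$, let $D$ be an $m$-basis type divisor compatible with $E$. By Theorem \ref{theorem-large-centres} and Fact \ref{fact-bj}(1), the zero locus of the multiplier ideal $\sJ:=\sJ(X,\lambda D)$ has dimension at most $n-c$.

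Let $X'$ be the intersection of $X$ with $n-c$ general hyperplanes through $p$. It is a smooth complete intersection of dimension $c\geq 2$ with $K_{X'}\sim(e-c-1)H$. Set $\sJ':=\sJ(X',\lambda D|_{X'})$. By the restriction theorem \cite[Sect.9.5.A]{Laz04} we have $\sJ'\subset\sJ\cdot\sO_{X'}$, with equality outside $p$. In particular the zero locus of $\sJ'$ is finite.

As $\lambda<c$, Nadel vanishing gives $H^1(X',\sJ'(e-1))=0$. For $i\geq2$ we have
$$
H^i(X',\sJ'(e-i))\simeq H^i(X',\sO_{X'}(e-i))=0.
$$
So $\sJ'(e)$ is globally generated by Castelnuovo--Mumford regularity, and $c$ general sections cut out a finite scheme of length $e^cd$. Hence the Hilbert--Samuel multiplicity of $\sJ'$ at $p$ is at most $e^cd$. An ideal of finite colength at a smooth point of a $c$-dimensional variety with log canonical threshold $t$ has multiplicity at least $(c/t)^c$ \cite{dFEM04}. Together with inversion of adjunction this yields
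$$
\lct_p(X,\sJ)\geq\lct_p(X',\sJ')\geq\frac{c}{e\,d^{1/c}},
$$
where the threshold of the trivial ideal is infinite. By the definition of the multiplier ideal we obtain
$$
\lambda S_m(E)-A(E)<\ord_E(\sJ)\leq\frac{e\,d^{1/c}}{c}\,A(E).
$$
Now let $m\to\infty$ and $\lambda\to\frac{2(n+1)}5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary-kstable}]
The assumption implies $n\geq9$. With $c=\lceil\frac n2\rceil$ we have $e=n+1-r\leq 2c$. The function $x\mapsto x^{1/(x-1)}$ is decreasing for $x>1$, so $d\leq15^{e/14}$ and
$$
d^{1/c}\leq15^{1/7}<\frac32.
$$
Proposition \ref{proposition-delta} gives $\delta(X,H)>\frac{n+1}{10}\geq r$. Thus $X$ is K-stable by Fact \ref{fact-bj}(3).
\end{proof}

\end{document}
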